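\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,enumerate}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\rhobar}{{\overline{\rho}}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
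\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{Two Fermat-type equations obstructed at levels $24$ and $96$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the asymptotic Fermat conjecture for $Ax^p+By^p+Cz^p=0$ when $ABC=\pm2^a3^b$ with $b\geq3$. We also show that $x^3+y^3=2z^p$ has only the obvious primitive solutions for all large primes~$p$. For both equations the modular method is obstructed by newforms of level $24$ or~$96$. We eliminate these forms using a Frey motive of rank three and automorphic forms on a definite unitary group.
\end{abstract}

\maketitle

\section{Introduction}

We study the Fermat equation with coefficients
\begin{equation}\label{E:main}
Ax^p+By^p+Cz^p=0,\qquad ABC=\pm2^a3^b,
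\end{equation}
where $p$ is a prime and $A,B,C$ are pairwise coprime integers. An integer solution is \emph{non-trivial} when $xyz\neq0$, and \emph{primitive} when $\gcd(x,y,z)=1$. The asymptotic Fermat conjecture (see~\cite{DS}) predicts that, if $A\pm B\pm C\neq0$ for all choices of signs, then there are no non-trivial solutions for large~$p$.

The modular method attaches to a solution a newform of weight~$2$ and level dividing~$96$. When $b\geq1$ and $a\in\{1,2,3\}$ the level is $96$ or~$24$, and such newforms exist: they come from the identities $1+2=3$, $1+3=4$ and $1+8=9$. They belong to elliptic curves with full $2$-torsion, without complex multiplication, and with the same inertial types as the Frey curve. Hence they survive the usual elimination arguments, even when \eqref{E:main} has no small solution.

The other cases of \eqref{E:main} were settled for large $p$ by Wiles~\cite{Wiles}, Ribet~\cite{Ribet} and Darmon--Merel~\cite{DM} for $b=0$, by Serre~\cite{Serre} for $a=0$, and by Kraus~\cite{Kraus97} for $a\geq4$. The values $a=1,2,3$ remain as exceptions in later work such as~\cite{BGMP}. The symplectic argument of Halberstadt and Kraus~\cite{HK,FK} can eliminate newforms of this kind for $p$ in certain congruence classes, but it gives nothing when all small integers are squares modulo~$p$. Our main result has no congruence condition.

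\begin{theorem}\label{T:fermat}
There is an absolute constant $p_0$ such that, for all primes $p>p_0$, all $a\geq0$ and all $3\leq b<p$, equation~\eqref{E:main} has no non-trivial solutions.
\end{theorem}

The identity $1+8=9$ shows that the statement fails for $b=2$. The finitely many equations with $a\in\{1,2,3\}$ and $b\in\{1,2\}$ are not solved here.

The newforms of level $96$ also obstruct an equation of signature $(3,3,p)$, and the same method applies to it.

\begin{theorem}\label{T:cubes}
For all sufficiently large primes $p$, the only non-trivial primitive solutions of $x^3+y^3=2z^p$ are $\pm(1,1,1)$.
\end{theorem}

Factoring $z^{2p}-x^2$, we deduce that $x^2+y^3=z^{2p}$ has no non-trivial primitive solutions with $y$ odd when $p$ is large.

Besides the Frey curve, our proofs use a hypergeometric motive of rank~$3$ over $\Q(\sqrt{-3})$. Using rigid local systems as Frey objects, and propagating modularity among them by congruences, are ideas of Darmon~\cite{Darmon}, who works in rank~$2$; see also~\cite{GP}. At one point we pass from a congruence modulo $p$ to one modulo~$3$; a switch of this kind is central to~\cite{BCDF}.

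\section{The Frey motive}

Both theorems will be deduced from the following one.

\begin{theorem}\label{T:elim}
Let $E:Y^2=X(X^2+a_2X+a_4)$ be an elliptic curve over $\Q$, semistable away from~$6$, and put $s=1-a_2^2/(4a_4)$. Let $p$ be a prime and assume that
\begin{enumerate}[(a)]
\item $E[p]\simeq W[p]$, up to a quadratic twist unramified outside $6$, for an elliptic curve $W$ of conductor $24$ or $96$;
\item $v_3(s)\geq5$;
\item there are primes $\ell,\ell'\geq5$ with $v_\ell(s)>0$, $v_{\ell'}(s)<0$ and $\ell\nmid v_{\ell'}(s)$.
\end{enumerate}
Then $p$ is bounded by an absolute constant.
\end{theorem}

The proof occupies Sections 2--4, in which we assume (a)--(c) and that $p$ is large. By the tables in~\cite{Cremona} we may take $W$ to be one of
\[
W_{24}:Y^2=X(X-1)(X+3),\qquad W_{96}:Y^2=X(X-1)(X+2).
\]
Both have $a_{13}=\pm2$, and $a_7(W_{96})=-4$. We also have
\[
j(E)=\frac{64(4s-1)^3}{s}=1728+\frac{64(s-1)(8s+1)^2}{s}.
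\]
Put $\omega=(-1+\sqrt{-3})/2$ and $K=\Q(\omega)$. Let $K_2$ be the completion of $K$ at $2$, with ring of integers~$\calO_2$. Frobenius elements are geometric, and $\eps$ is the cyclotomic character.

The first lemma does not use hypothesis (c).

\begin{lemma}\label{L:basic}
Let $q\geq5$ be a prime.
\begin{enumerate}[(i)]
\item If $v_q(s)\neq0$, then $q\neq p$, $p\mid v_q(s)$ and $q\geq(\sqrt p-1)^2$.
\item If $v_q(1-s)$ is positive, then it is even.
\item We have $s\equiv2,4,6,7,10$ or $11\pmod{13}$. If $W=W_{96}$, then $s\equiv2$ or $4\pmod7$.
\end{enumerate}
\end{lemma}

\begin{proof}
The curve $E$ has multiplicative reduction at $q$ exactly when $v_q(s)\neq0$. We exclude $q=p$ as in \cite[\S4]{FN}: it would give $a_p(W)\equiv\pm1\pmod p$, hence $a_p(W)=\pm1$ by the Hasse bound, whereas $a_p(W)$ is even. For $q\neq p$ the module $E[p]$ is unramified at $q$, so $p\mid v_q(j(E))$ and $a_q(W)\equiv\pm(q+1)\pmod p$. This gives (i). At a prime of good reduction $v_q(j(E)-1728)$ is even, which gives (ii). Finally, $E$ has good reduction at $q=7,13$ with $a_q(E)=\pm a_q(W)$, and (iii) follows by counting points for each residue of~$s$.
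\end{proof}

\begin{lemma}\label{L:two}
The wild inertia group at $2$ acts on $\Sym^2H^1(W)$ through $(\Z/2\Z)^2$, as the sum of its three non-trivial characters. For $W_{24}$ these are permuted transitively by inertia, and the Swan conductor is~$1$. For $W_{96}$ they are restrictions of characters of $K_2^\times$, and correspond to the three non-trivial characters of $(1+2\calO_2)/(1+4\calO_2)$.
\end{lemma}

\begin{proof}
The exponent of $2$ in the conductor of $W$ is odd, so wild inertia acts on $H^1(W)$ through the quaternion group $Q_8$. This gives the first claim. For $W_{24}$ we have $v_2(\Delta)=8$, so the image of inertia is $\SL_2(\F_3)$. As $H^1(W_{24})$ has Swan conductor~$1$, the non-trivial higher ramification groups have orders $8,2,2$, and the symmetric square has Swan conductor $3\cdot8/24=1$. For $W_{96}$ we have $c_4=112$ and $\Delta=2^6\cdot9$, which is a cube in $\Q_2$. The three characters are read off from the $3$-division field: they belong to the square roots of $c_4-12\omega^i\Delta^{1/3}=16(7-3\omega^i9^{1/3})$, and these generate extensions of $K_2$ of conductor~$4$.
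\end{proof}

Let $N$ be a multiple of $6$, and let $\eta$ be the quadratic character of $\mu_N$. Let $\boldsymbol\chi=(\chi_1,\chi_2,\chi_3)$ be a triple of characters $\mu_N\to\Qbar^\times$ of even order with product $\eta$. For a place $\lambda$ of $\Qbar$, write $\calL_\chi(f)$ for the $\lambda$-adic Kummer sheaf of a function $f$, extended by zero, and $\chi_D$ for the Kummer character of a constant~$D$. Over $\Q(\mu_N)$ we define
\[
\calM(\boldsymbol\chi)=R^2m_!\bigl(\calL_{\chi_1}(1-x_1)\boxtimes\calL_{\chi_2}(1-x_2)\boxtimes\calL_{\chi_3}(1-x_3)\bigr),
\]
where $m:\Gm^3\to\Gm$ is the map $t=x_1x_2x_3$. Let $M(\boldsymbol\chi)$ be the fibre at $t=s$. Up to a constant twist $\calM(\boldsymbol\chi)$ is a hypergeometric sheaf, and the following facts are standard.

\begin{proposition}[{\cite[Chapter 8]{Katz}, \cite[\S3]{BH}, \cite{Fedorov}}]\label{P:hyp}\leavevmode
\begin{enumerate}[(i)]
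\item Over $t\neq0,1,\infty$ the other direct images vanish, and $\calM(\boldsymbol\chi)$ is lisse of rank $3$ and pure of weight $2$, with dual $\calM(\boldsymbol\chi^{-1})(2)$.
\item The local monodromy $T_0$ is regular unipotent, $T_1$ is a reflection of order $2$, and $T_\infty$ has the same eigenvalues as on $\bigoplus_i\calL_{\chi_i}(t)$. These data determine the sheaf geometrically.
\item For $\lambda\nmid2$ the geometric monodromy is irreducible modulo $\lambda$, and $T_0$ remains regular unipotent modulo~$\lambda$.
\item The representations $M(\boldsymbol\chi)$ form a weakly compatible system with Hodge--Tate weights $0,1,2$ at every embedding. If $s$, $1-s$ and $N$ are units at a prime $\fq$, then
\begin{equation}\label{E:trace}
\tr\bigl(\Frob_\fq\mid M(\boldsymbol\chi)\bigr)=\sum_{x_1x_2x_3=s}\chi_1(1-x_1)\chi_2(1-x_2)\chi_3(1-x_3),
\end{equation}
where the $x_i$ lie in the residue field and the $\chi_i$ are viewed as power residue characters.
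\end{enumerate}
\end{proposition}

For (iii), note that the monodromy group is generated by the companion matrices of two polynomials that remain coprime modulo $\lambda$. From (i) and \eqref{E:trace} we get $M^c\simeq M^\vee\eps^{-2}$ after semisimplification, where $c$ is complex conjugation. The sign of this polarization is $+1$, since the rank is odd. By construction, the semisimplified reduction of $M(\boldsymbol\chi)$ modulo $\lambda$ depends only on $\boldsymbol\chi$ modulo~$\lambda$.

We need the action of inertia at odd primes, including those dividing $N$. Fix an odd prime~$q$. If $q^k$ exactly divides the order of $\chi_i$, set $\varpi_i=1$ for $k=0$, and $\varpi_i=q^{k-1}(1-\zeta_q)^q$ for $k\geq1$.

\begin{proposition}\label{P:inertia}
Let $w\mid q$ be a place of $\Q(\mu_N)$ and let $\lambda\nmid q$. If $n=v_w(s/\varpi_1\varpi_2\varpi_3)$ is positive, then inertia at $w$ acts tamely on $M(\boldsymbol\chi)$, with a generator acting as $T_0^n$. If $q\nmid N$, the same holds with $T_1^n$ when $n=v_w(1-s)>0$, and with $T_\infty^n$ when $n=v_w(1/s)>0$.
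\end{proposition}

\begin{proof}
Let $\calO$ be the completed local ring at $w$. For $\varpi\in\calO$ let $U(\varpi)\subset\mathbb G_{m,\calO}$ be the open subscheme where $1-\varpi x$ is invertible. By Abhyankar's lemma it suffices to show that the pullback of $\calM(\boldsymbol\chi)$ by $t=\varpi_1\varpi_2\varpi_3x$ extends to a lisse sheaf on $U(\varpi_1\varpi_2\varpi_3)$.

The sheaf $\calL_i=\calL_{\chi_i}(1-\varpi_ix)$ extends to a lisse sheaf on $U(\varpi_i)\cup\{x=0\}$. This is clear if $k=0$. If $k\geq1$, we use the degeneration of Kummer covers to Artin--Schreier covers~\cite{SOS}. In the completion at the generic point of the special fibre, $1-\varpi_ix$ is the $q^{k-1}$-th power of $1-(1-\zeta_q)^qx+\cdots$. A $q$-th root of this element generates an unramified extension with residual equation $y^q-y=\pm x$, and purity of the branch locus gives the extension of $\calL_i$. In both cases $R\Gamma_c(\A^1,\calL_i)=0$ on both geometric fibres. Hence the specialization map for $R\Gamma_c(\Gm,\calL_i)$ is an isomorphism.

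Let $\calF_j$ be the multiplicative $!$-convolution of $\calL_1,\dots,\calL_j$ over $\calO$, extended by zero to $\PP^1_\calO$. Suppose that $\calF_j$ is lisse on $U(\varpi_1\cdots\varpi_j)$. We claim that it is universally locally acyclic over $\calO$. It is tame along the horizontal boundary divisors, so its vanishing cycles are supported where these divisors meet, that is, at most at the point $\infty$ of the special fibre. They therefore compute the cone of the specialization map for $R\Gamma_c(\Gm,\calF_j)$, which is zero by the K\"unneth formula. The claim follows, and it holds likewise for each~$\calL_i$.

Now consider $\calF_j(x)\otimes\calL_{j+1}(x'/x)$ on $\PP^1$ over the base $U(\varpi_1\cdots\varpi_{j+1})$, with coordinate~$x'$. Near a point with $x\neq0$, one of the two factors may be replaced by a lisse sheaf. Near a point with $x=0$, the second factor vanishes along $x=0$, and off this divisor the first is \'etale locally a successive extension of constant sheaves, since its monodromy at $0$ is unipotent. So the product is locally acyclic over the base, and its direct image $\calF_{j+1}$ is lisse there. We conclude by induction, because the generic fibre of $\calF_3[2]$ is the required pullback.
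\end{proof}

Let $V$ be the prime-to-$6$ part of the denominator of $s$. The curve $E$ is a quadratic twist of the fibre at $t=s$ of the family
\[
Y^2=X\bigl(X^2+2(1-t)X+1-t\bigr),
\]
whose singular fibres at $0,1,\infty$ have types $I_1$, $III$, $I_2^*$. By Proposition~\ref{P:hyp}(ii), the symmetric square of this family twisted by $\calL_\eta(1-t)$ is geometrically isomorphic to $\calM(\eta,\eta,\eta)$. Both sheaves are defined over $\Q$ and are self-dual with multiplier $\eps^{-2}$, so they differ by a quadratic character of $G_\Q$. Comparing ramification, we find a divisor $d$ of $6$, possibly negative, such that
\begin{equation}\label{E:clausen}
M(\eta,\eta,\eta)\otimes\eta_{dV}\simeq\Sym^2H^1(E).
\end{equation}
Choose $i$ with $4^iV\equiv\pm1\pmod9$ and put $D=d^34^iV$. Let $\sigma$ be a character of order~$6$. Our Frey motive is the compatible system of representations of $G_K$
\[
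\rho=M(\sigma,\sigma,\sigma)\otimes\sigma_D.
\]

\begin{proposition}\label{P:ram}
For $\lambda\nmid3$, inertia at $\sqrt{-3}$ acts on $\rho_\lambda$ through a regular unipotent element. At the places above a prime $q\geq5$, and for $\lambda\nmid q$, inertia acts unipotently, and trivially if $v_q(s)=0$. For $\lambda\mid p$ the reduction $\rhobar_\lambda$ is unramified outside~$6p$.
\end{proposition}

\begin{proof}
At $\sqrt{-3}$ we apply Proposition~\ref{P:inertia} with $n=2v_3(s)-9>0$, noting that $\sigma_D$ is unramified there by the choice of $i$. At primes dividing $V$, the character $\sigma_D$ cancels the scalar part of the power of $T_\infty$. The rest follows from Lemma~\ref{L:basic}, since $T_1^2=1$ and the $p$-th power of a unipotent element of $\GL_3(\overline\F_p)$ is trivial.
\end{proof}

\section{Automorphy and level lowering}

A $3$-dimensional representation over a CM field will be called \emph{automorphic} if it is attached to a conjugate self-dual, regular algebraic, cuspidal representation of weight zero. Such representations satisfy local-global compatibility at all finite places (see~\cite{Caraiani}). Automorphy ascends and descends along soluble CM extensions over which the representation stays irreducible \cite[Lemma 2.2.2]{BLGGT}. We say that a representation is \emph{potentially Steinberg} at $w$ if its monodromy operator at $w$ has rank~$2$ and its restriction to the decomposition group is triangular with diagonal $\xi,\xi\eps^{-1},\xi\eps^{-2}$, for some $\xi$ of finite order.

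With $\ell$ as in (c), let $\psi$ be a character of order $\ell^k$, where $k\in\{1,2\}$. Put $L=\Q(\mu_{6\ell^k})$ and
\[
M_0=M(\sigma,\sigma,\sigma),\quad M_1=M(\sigma\psi,\sigma,\sigma\psi^{-1}),\quad M_2=M(\eta\psi,\eta,\eta\psi^{-1}),\quad M_3=M(\eta,\eta,\eta).
\]
Over $L$ we have $M_0\equiv M_1$ and $M_2\equiv M_3$ at places $\lambda\mid\ell$, and $M_1\equiv M_2$ at places $\lambda\mid3$. For $M_1$ and $M_2$ at a place above $\ell$, the integer $n$ of Proposition~\ref{P:inertia} is
\[
(\ell-1)v_\ell(s)-2\ell\quad(k=1),\qquad \ell\bigl((\ell-1)(v_\ell(s)-2)-2\ell\bigr)\quad(k=2).
\]
Both numbers are positive. If $3$ divides the first, then $\ell\not\equiv1\pmod3$, so $3$ does not divide the second. We fix $k$ so that $3\nmid n$.

\begin{lemma}\label{L:pot}
Every member of each system $M_i$ is irreducible, and is potentially Steinberg at all odd places where $s$ has positive valuation. For $\lambda\nmid2$, wild inertia at $2$ acts in the same way on all four systems, and it acts on $\rho$ as on $\Sym^2H^1(W)$.
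\end{lemma}

\begin{proof}
Let $w\mid3$ have norm $Q$, and let $\lambda\nmid3$. Inertia at $w$ acts through a regular unipotent element, so Frobenius has eigenvalues $\alpha,\alpha Q,\alpha Q^2$, and a subrepresentation of dimension $h$ carries the first $h$ of them. Its determinant is an algebraic Hecke character of weight $2h$, so $|\alpha|^hQ^{h(h-1)/2}=Q^h$. The case $h=3$ gives $|\alpha|=1$, which rules out $h=1,2$.

A regular, irreducible, odd polarized compatible system over a CM field is potentially automorphic, and its Weil--Deligne representation at $w$ is independent of $\lambda$ away from the residue characteristic of $w$ \cite[Theorem 5.4.1 and Corollary 5.4.3]{BLGGT}. By Proposition~\ref{P:inertia} and local-global compatibility, the monodromy at the places in question has rank~$2$ for every $\lambda$. This forces the triangular shape; when $\lambda$ and $w$ have the same residue characteristic, it does so by weak admissibility. The character $\xi$ has finite order because $\eps^3\det M_i$ does.

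A representation of a finite $2$-group is determined by its reduction at any odd place. So the last assertion follows from the three congruences, from \eqref{E:clausen} and from~(a).
\end{proof}

\begin{lemma}\label{L:irred}
Let $r=\ell$, or let $r=p$ and assume that $\rho$ is crystalline at $p$. Then $\rhobar_\lambda$ is irreducible on $G_{K(\mu_{r^2})}$ for all $\lambda\mid r$.
\end{lemma}

\begin{proof}
If $W=W_{24}$, then inertia at $2$ already acts irreducibly, by Lemmas~\ref{L:two} and~\ref{L:pot}. Assume $W=W_{96}$, and recall that $r$ is large by Lemma~\ref{L:basic}.

Write $7=\pi\bar\pi$ in $\Z[\omega]$. For $s\equiv2,4\pmod7$ and the character with $\sigma(3)=1+\omega$, the sum \eqref{E:trace} equals $-3-6\omega$ and $3-3\omega$ respectively. Both have norm $27$. The character $\eps^3\det\rho$ has finite order and takes values in $K$. By purity, the characteristic polynomial of $\rho(\Frob_\pi)$ is therefore
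\[
P(X)=X^3-\tau X^2+7u\bar\tau X-7^3u,\qquad u\in\mu_6,\quad\tau\in3\sqrt{-3}\,\mu_6.
\]

Suppose $\rhobar_\lambda$ has a constituent $\theta$ of dimension $1$. Then $\theta^{18}$ is unramified outside $r$, by Proposition~\ref{P:ram} and Lemma~\ref{L:pot}. On inertia at $r$, the character $\theta$ is a product of fundamental characters with exponents in $\{0,-1,-2\}$, up to a character of order dividing~$18$. For $r=p$ this is Fontaine--Laffaille theory, and for $r=\ell$ it follows from the triangular shape, in which $\xi^{18}=1$. By class field theory, $P$ has a root $\alpha$ with $\alpha^{18}\equiv(\pi^i\bar\pi^j)^{18}\pmod\lambda$ for some $0\leq i,j\leq2$. Since $r$ is large this is an equality, and then $i+j=2$. The roots of $P$ have distinct valuations at $\pi$, so $\alpha\in K$. The equation $P(\alpha)=0$ now reads
\[
\alpha(\alpha-\tau)=7u(\bar\alpha-\bar\tau).
\]
As $\alpha-\tau$ is prime to $3$, its norm must be a square if $i=1$, and $7$ times a square otherwise. However, this norm is $76-(\alpha\bar\tau+\bar\alpha\tau)$. It lies in $\{13,76,139\}$ in the first case and in $\{4,31,49,103,121,148\}$ in the second. Hence $\rhobar_\lambda$ is irreducible.

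If it became reducible over $K(\mu_{r^2})$, it would be isomorphic to its twist by the cubic character $\bar\eps^{(r-1)/3}$. This is impossible for large $r$, because the ratios of its tame inertia characters at $r$ have exponents of absolute value at most~$2$.
\end{proof}

Recall from~\cite{Thorne} that a finite subgroup $H\subset\GL_n(\overline\F_r)$ is \emph{adequate} if its semisimple elements span the matrix algebra $M_n$, and $H^1(H,\overline\F_r)=H^1(H,M_n/\overline\F_r)=0$.

\begin{lemma}\label{L:adequate}
For $\lambda\mid3$, the image $H$ of $G_L$ in the reduction of $M_2$ is adequate.
\end{lemma}

\begin{proof}
Exchanging $x_1$ and $x_3$ shows that $\calM(\eta\psi,\eta,\eta\psi^{-1})$ is self-dual up to Tate twist. It is residually irreducible, so $H\subset\mathrm O_3(\overline\F_3)=\{\pm1\}\times\PGL_2(\overline\F_3)$. The image of $H$ in $\PGL_2(\overline\F_3)$ contains $(\Z/2\Z)^2$, from inertia at $2$. It contains an element of order $3$, from inertia at $\ell$, because $3\nmid n$. It contains an element of order $\ell$, from inertia at $\ell'$, by (c). By Dickson's classification it is $\PSL_2(\F_{3^f})$ or $\PGL_2(\F_{3^f})$, with $f\geq3$ since $\ell>5$. For $f\geq3$ every non-trivial irreducible representation of $\SL_2(\F_{3^f})$ over $\overline\F_3$ has adequate image \cite[Corollary 9.4]{GHT}. Thus $H$ has an adequate normal subgroup of index prime to $3$, and so it is adequate.
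\end{proof}

At $3$ we must work over a field containing the cube roots of unity. Thorne's minimal lifting theorem allows this, but it is stated for potentially crystalline representations. We need the following variant.

\begin{proposition}\label{P:lift}
Let $F\supset K$ be a CM field, and let $R,R':G_F\to\GL_3(\Qbar_3)$ be almost everywhere unramified, with the same reduction and adequate residual image. Assume that $R'$ is automorphic and that $R^c\simeq R^\vee\eps^{-2}$. Assume also that at each finite place they are either both potentially unramified or both potentially Steinberg, the latter at all places above~$3$. Then $R$ is automorphic.
\end{proposition}

\begin{proof}
By \cite[Theorem 5.1]{Thorne}, the conclusion holds under the above global hypotheses if, at every finite place $w$, the restriction of $R'$ lies on a unique irreducible component of the local lifting ring and the restriction of $R$ lies on that component. For $w\mid3$ Thorne uses crystalline lifting rings and hyperspecial level. His patching argument uses two properties of this choice: the rings are reduced, flat and equidimensional of dimension $10+3[F_w:\Q_3]$, and the Galois representations of the automorphic forms of that level define points on them. Semistable lifting rings and Iwahori level have the same two properties, by \cite[Theorem 3.3.4]{Kisin} and~\cite{Caraiani}. We use them instead, and it remains to check the condition on components.

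We make a soluble CM base change that preserves the residual image. After it, at each $w$ either both representations are unramified, in which case the condition is automatic, or both are residually trivial and triangular with diagonal $1,\eps^{-1},\eps^{-2}$. Consider the second case. Conjugation by $\GL_3$ preserves the components, so we may take both representations to be upper triangular. The maximal pro-$3$ quotient of $G_{F_w}$ is a Demushkin group, with $g\geq2$ generators, one relation and dualizing character $\eps$. Upper triangular lifts with the given diagonal are thus described by $3g$ variables. The relation imposes no condition on the two entries just above the diagonal, because $\eps$ is the dualizing character. In the corner it imposes one equation, whose reduction is the cup product of those two entries. This is a non-degenerate bilinear form in $g+g$ variables, hence absolutely irreducible. So these lifts form a geometrically irreducible family, and for $w\mid3$ they are all semistable. Finally, $R'$ is a smooth point of the generic fibre of the lifting ring, because its Weil--Deligne representation is generic (\cite[Lemma 1.3.2]{BLGGT} and \cite[Theorem D]{Allen}). The unique component through $R'$ therefore contains the whole family, including~$R$.
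\end{proof}

\begin{proposition}\label{P:aut}
The system $\rho$ is automorphic over $K$.
\end{proposition}

\begin{proof}
Let $L_0=K(\zeta_{\ell^k}+\zeta_{\ell^k}^{-1})$, so that $\zeta_\ell\notin L_0$ and $L_0(\zeta_\ell)=L$. We will use \cite[Theorem 2.4.1]{BLGGT} over $L_0$: for $\ell\geq11$, an ordinary polarized $\ell$-adic representation of dimension $3$ is automorphic if its reduction is irreducible on $G_L$ and comes from an ordinary automorphic representation. All the representations below are ordinary at $\ell$, by Lemma~\ref{L:pot}.

The system $M_3$ is automorphic over $L_0$, by \eqref{E:clausen}, the modularity of $E$ and the symmetric square lift. A non-CM elliptic curve over $\Q$ with a non-trivial cyclic rational isogeny has surjective mod $\ell$ representation for $\ell>37$ \cite{Lemos}. So for $\lambda\mid\ell$ the reduction of $M_3$ is irreducible on $G_L$. The same is true of $M_0$, by Lemma~\ref{L:irred}.

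Exchanging $x_1$ and $x_3$ shows that $M_2$ is invariant under $\Gal(L/L_0)$. It has two extensions to $G_{L_0}$, and exactly one of them has the same reduction as $M_3$. By this uniqueness, that extension is conjugate self-dual. It is therefore automorphic, and so $M_2$ is automorphic over~$L$.

Next we apply Proposition~\ref{P:lift} to $M_1$ and $M_2$, using Lemma~\ref{L:adequate}. Both are potentially Steinberg at the odd places where $s$ has positive valuation. At the other odd places both are potentially unramified, since $T_1$ and $T_\infty$ have finite order. The same holds above $2$, where wild inertia acts by three distinct characters. Hence $M_1$ is automorphic over~$L$.

Finally, $M_1$ has a conjugate self-dual extension to $G_{L_0}$ with the same reduction as $M_0$, and this extension is automorphic by descent. The ordinary lifting theorem shows that $M_0$ is automorphic over $L_0$, hence over $K$. The character $\sigma_D$ is conjugate self-dual because $D\in\Q$, so $\rho$ is automorphic as well.
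\end{proof}

\begin{proposition}\label{P:lower}
There is an automorphic system $R$ over $K$, of conductor supported at $6$, which is congruent to $\rho$ at a place above $p$ and has the same restrictions to inertia as $\rho$ at $2$ and $\sqrt{-3}$. The system $R$ belongs to a finite set independent of $E$ and $p$. Moreover, $\det R=\eps^{-3}$, and its automorphic representation $\Pi$ is Steinberg at $\sqrt{-3}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{L:basic} and Proposition~\ref{P:ram}, the automorphic representation of $\rho$ is unramified at $p$. So for $\lambda\mid p$ the representation $\rho_\lambda$ is crystalline in the Fontaine--Laffaille range, and Lemma~\ref{L:irred} applies. Under these conditions $\rhobar_\lambda$, which is unramified outside $6p$, has a polarized lift unramified outside $6p$ that lies on the same local components as $\rho_\lambda$ at the places above $6p$. This is \cite[Theorem 4.3.1]{BLGGT}, with the restriction to split places removed in \cite[\S5]{BG}. The lift is automorphic by \cite[Theorem 4.2.1]{BLGGT}, and it has the stated restrictions to inertia by \cite[Lemma 1.3.4]{BLGGT}.

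The conductor of $R$ is bounded by Lemmas~\ref{L:two} and~\ref{L:pot}, which gives finiteness. The finite order character $\eps^3\det R$ is tame at $2$ and unramified elsewhere. It is trivial, since $K$ has trivial ray class group modulo $2$. At $\sqrt{-3}$, therefore, $\Pi$ is the twist of the Steinberg representation by an unramified character whose cube is trivial. That character is conjugate self-dual, so its square is trivial too.
\end{proof}

\section{Proof of Theorem~\ref{T:elim}}

Suppose that there are pairs $(E,p)$ satisfying (a)--(c) with $p$ arbitrarily large. We may assume that $W$ and $R$ are the same for all of them. Let $S$ be the restriction of $\Sym^2H^1(W)$ to $G_K$. We will prove that $R\simeq S$, and then compare traces at~$13$.

\begin{lemma}\label{L:tame}
If $W=W_{96}$, then $R$ and $S$ have the same restriction to inertia at~$2$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{L:two} and~\ref{L:pot}, the restriction of $R$ at $2$ is a sum of three characters of $K_2^\times$ with distinct wild parts. The involution $\theta\mapsto\theta^{-c}$ exchanges two of them, and it fixes every character of $\F_4^\times$. Since $\det R$ is unramified at $2$, all three have the same restriction $\nu$ to $\mu_3\subset\calO_2^\times$. We must show that $\nu=1$.

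Permute the variables in \eqref{E:trace} cyclically. The orbits of size $3$ contribute multiples of $3$, and $\sigma^3=\eta=\eta^3$. Hence $M_0$ and $M_3$ have the same Frobenius traces modulo $3\Z[\omega]$. Now fix a prime $\fq\nmid6$ of $K$ of degree one, and take $p$ large in terms of $\fq$. The congruences modulo $p$ then become equalities, so $a_\fq(E)=\pm a_\fq(W)$. Discarding a set of $\fq$ of density zero, we may assume that $W$ modulo $\fq$ is not geometrically isogenous to a curve with $j=1728$. Then $s\not\equiv1\pmod\fq$, formula \eqref{E:trace} applies, and $\tr R(\Frob_\fq)=\tr\rho(\Frob_\fq)$. By \eqref{E:clausen} and Chebotarev's theorem, the $3$-adic representations satisfy
\begin{equation}\label{E:mod3}
\tr R(g)\in\mu_3\cdot\tr S(g)+3\Z_3[\omega]\qquad\text{for all }g\in G_K.
\end{equation}

The reduction $\overline S$ has image $A_4$, acting by signed permutation matrices. It is absolutely irreducible and is induced from $K'=K(\Delta^{1/3})=K(\sqrt[3]3)$. By \eqref{E:mod3}, the representation $R$ has reduction $\overline S$ and is defined over $\Z_3[\omega]$. Write $R\equiv(1+\sqrt{-3}\,\kappa)\overline S\pmod3$ for a cocycle $\kappa$ with values in $M_3(\F_3)$. By \eqref{E:mod3} again, $\tr R$ vanishes modulo $3$ outside $G_{K'}$. So $\tr(\kappa(h)\gamma)=0$ for all $h\in\ker\overline S$ and all $\gamma\in A_4$ of order~$3$. These $\gamma$ span the off-diagonal matrices, so $\kappa(h)$ is diagonal. The off-diagonal part of $\kappa$ is thus inflated from $A_4$. It is a coboundary, since the normal subgroup of order $4$ fixes no non-zero off-diagonal matrix. We conclude that $R$ modulo $3$ is induced from a character $\theta\cdot(1+\sqrt{-3}\,\phi)$ of $G_{K'}$, with $\theta$ quadratic and $\phi:G_{K'}\to\F_3$ a homomorphism.

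The character $\phi$ is unramified outside $6$. Inertia at $\sqrt{-3}$ fixes a primitive vector of $R$, because $\Pi$ is Steinberg there, and $K'/K$ is totally ramified at this prime. So $\phi$ is unramified above $3$ as well. The prime $2$ splits completely in $K'/K$, and at each place above it $1+\sqrt{-3}\,\phi$ agrees with $\nu$ on $\mu_3$. By Artin reciprocity, $\nu$ is trivial on the norm to $K$ of every unit of $K'$. Now $K'=K(\beta)$ with $\beta^3=-\sqrt{-3}$, and $1+\beta-\omega^2\beta^2$ has norm~$\omega$. Hence $\nu=1$.
\end{proof}

\begin{proposition}\label{P:unique}
We have $R\simeq S$.
\end{proposition}

\begin{proof}
Let $G/\Q$ be the unitary group of $x_1\bar x_1+x_2\bar x_2+x_3\bar x_3$, and let $U_q\subset G(\Q_q)$ be the stabilizer of $\Lambda=\Z[\omega]^3$. We use Rogawski's classification \cite[\S\S13.2, 13.3, 14.6]{Rogawski}. A conjugate self-dual cuspidal representation $\Pi$ of weight zero is the base change of a stable packet of $G$ that is trivial at infinity, and every member of this packet is automorphic. For both $R$ and $S$ we choose the Steinberg representation at $3$ and the $U_q$-spherical member at each $q\geq5$. It suffices to choose members at $2$ for which the two automorphic representations have a non-zero vector in common.

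The lattice $\Lambda$ is alone in its genus~\cite{Feit}. Its automorphism group $\mu_6\wr S_3$ maps onto the reduction $\mathrm O_3(\F_3)$ of $U_3$. Let $U_3'$ be the group of $g\in G(\Q_3)$ with $\det g\equiv1\pmod{\sqrt{-3}}$ that stabilize the lattice $\{x\in\Lambda:x_1+x_2+x_3\equiv0\bmod\sqrt{-3}\}$. This is a parahoric subgroup, and $J=U_3\cap U_3'$ is an Iwahori subgroup of index $4$ in it. We obtain
\[
G(\A_f)=G(\Q)\cdot\Bigl(U_2\times J\times\prod_{q\geq5}U_q\Bigr).
\]
Let $\Gamma'\subset G(\Q)$ be generated by the reflections of order $3$ in the coordinate vectors and in $(1,1,1)$. This is the Hessian reflection group, of order $648$. It lies in $U_3'$ and in every $U_q$ with $q\neq3$. It has no non-trivial normal $2$-subgroup, so reduction modulo $2$ maps it isomorphically onto the unitary group $G(\F_2)$, which has the same order. Its monomial subgroup $\Gamma=\Gamma'\cap J$ has index $4$, so $U_3'=\Gamma'J$.

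An automorphic form fixed by $J\times\prod_{q\geq5}U_q$ is thus determined by its restriction $f$ to $U_2$, and $f$ is left invariant under $\Gamma$. The Steinberg representation has a vector fixed by $J$ and none fixed by $U_3'$. So the forms that we consider also satisfy
\begin{equation}\label{E:new}
\sum_{\gamma\in\Gamma'}f(\gamma g)=0\qquad\text{for all }g\in U_2.
\end{equation}

(1) Suppose $W=W_{24}$. Let $I\subset U_2$ be an Iwahori subgroup, and let $I^+\supset I^{++}$ be the next two terms of its standard filtration, so that $I^+/I^{++}\simeq\F_4\times\F_2$. Call a character of this quotient \emph{generic} if it is non-trivial on both factors. The three generic characters are conjugate under $I$. The group $\Gamma$ contains a Sylow $3$-subgroup of $\Gamma'$, and $I^+$ is a Sylow pro-$2$ subgroup of $U_2$. Hence $U_2=\Gamma I^+$, and each character of $I^+$ has an eigenspace of dimension at most $1$ among the functions $f$. It remains to show that the packet at $2$ has a member containing a generic character.

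The parameter of $\Pi_2$ is irreducible with Swan conductor $1$, so $\Pi_2$ is a simple supercuspidal representation of $\GL_3(K_2)$; see~\cite{BuH}. Use a tilde for the corresponding subgroups of $\GL_3(K_2)$. The vectors of $\Pi_2$ fixed by $\widetilde I^{++}$ form the sum of one orbit of generic characters under the diagonal torus, each occurring once. This space has dimension $(4-1)^2=9$.

Let $H$ be $I^{++}$ or the pro-unipotent radical of a parahoric subgroup. Then $H$ satisfies the Lang-type hypotheses of Kottwitz~\cite{Kottwitz}, so the normalized characteristic functions of $H$ and $\widetilde H$ have matching stable orbital integrals. The character identity defining local base change \cite[\S13.2]{Rogawski} gives
\[
\sum_{\pi}\dim\pi^H=\pm\tr\bigl(\iota\mid\Pi_2^{\widetilde H}\bigr),
\]
where $\pi$ runs through the packet and $\iota$ is an involution. For $H=I^{++}$ the right side is odd, hence non-zero. For the other groups $H$ it is zero, because $\Pi_2$ has positive depth. A non-generic character of $I^+/I^{++}$ is trivial on one of these other groups. So some $\pi$ contains a generic character. The same argument applies to~$S$.

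(2) Suppose $W=W_{96}$. Let $B\supset T$ be a Borel subgroup and a maximal torus of $G$ over $\Z_2$, and let $U(2)\supset U(4)$ be the principal congruence subgroups of $U_2$. By Lemma~\ref{L:tame}, the packets of $R$ and $S$ at $2$ are principal series whose inducing characters have the same restriction $\mu$ to $T(\Z_2)$. This character is quadratic and trivial modulo $4$. Both principal series contain a vector on which $B(\Z_2)U(4)$ acts through $\mu$. The corresponding functions $f$ lie in $\mathcal V^\Gamma$, where $\mathcal V=\Ind_{B(\Z_2)U(4)}^{U_2}\mu$.

On $T(\Z_2)\cap U(2)$ the character $\mu$ is given, through the trace form, by an element $X$ of the Lie algebra of $T$ over $\F_2$. This element is regular, because the three wild characters are distinct. The eight characters of $U(2)/U(4)$ that extend $\mu$ from $B(\Z_2)\cap U(2)$ are therefore permuted simply transitively by the unipotent radical of $B(\F_2)$. One of them is given by $X$ itself. It follows that $\mathcal V$ is induced from a quadratic character of $T(\Z_2)U(2)$. Thus, as a representation of $\Gamma'\simeq G(\F_2)$, the space $\mathcal V$ is the permutation representation on the cosets of $T(\F_2)$, a group of order~$9$.

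Consequently $\dim\mathcal V^{\Gamma'}=1$, while $\dim\mathcal V^\Gamma$ is the number of orbits of $T(\F_2)$ on the four points of $\Gamma'/\Gamma$. This action is non-trivial, because $T(\F_2)$ contains a reflection and the conjugates of that reflection generate $G(\F_2)$. So there are two orbits. The functions in $\mathcal V^\Gamma$ satisfying \eqref{E:new} therefore form a line, as required.
\end{proof}

We can now finish the proof. Let $\fq\mid13$ be a prime of $K$. By Proposition~\ref{P:unique}, the trace of $\rho(\Frob_\fq)$ is congruent to $a_{13}(W)^2-13=-9$ at a place above $p$. This trace lies in $\Z[\omega]$ and has absolute value at most $39$, so it equals $-9$. We reduce \eqref{E:trace} modulo the prime above $13$ at which $\sigma(x)\equiv x^2$. Since
\[
\sum_{x_1x_2x_3=s}(1-x_1)^2(1-x_2)^2(1-x_3)^2=1-8s+s^2\quad\text{in }\F_{13},
\]
and since $-9$ and the sixth roots of unity are squares in $\F_{13}$, we find that $1-8s+s^2$ is a square modulo $13$. But for the residues $s\equiv2,4,6,7,10,11$ of Lemma~\ref{L:basic} its values are $2,11,2,7,8,8$. None of these is a square, a contradiction. \qed

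\begin{remark}
The symplectic argument sees the valuation $v_3(s)$ only modulo squares in $\F_p$. For the motive $\rho$ the corresponding quantity is $2v_3(s)-9$, and we have used only that it is positive. Hypothesis (b) is natural, because the isogeny class of $W_{24}$ contains a curve with $s=81/32$.
\end{remark}

\section{Proof of Theorem~\ref{T:fermat}}

Take a non-trivial solution of \eqref{E:main}, and divide the three terms by their greatest common divisor. We obtain pairwise coprime integers with $u+v+w=0$, such that $p\mid v_q(uvw)$ for all primes $q\geq5$ and $v_3(uvw)\equiv b\pmod p$. As $3\leq b<p$, we may assume that $27\mid w$.

The Frey curve $E:Y^2=X(X-u)(X+v)$ is semistable away from $2$, and $s=w^2/(4uv)$. By modularity, Mazur's theorem and level lowering, $E[p]$ or its twist by $-1$ arises from a newform of weight $2$. The level divides $6$ unless $v_2(uvw)\in\{1,2,3\}$, in which case it divides $96$ and is not divisible exactly by $2^4$; see~\cite{Kraus97}. So $v_2(uvw)\leq3$ and the level is $24$ or $96$. Thus (a) and (b) of Theorem~\ref{T:elim} hold, and it suffices to prove (c) for large~$p$.

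Suppose that (c) fails. Let $n$ be the product of the odd primes dividing $w$, and put $m=pn/3$. We have $p\nmid n$ by Lemma~\ref{L:basic}, so $m\mid v_q(uv)$ for all $q\geq5$. Hence
\[
u=\pm2^iu_0^m,\qquad v=\pm2^jv_0^m,\qquad i+j\leq3,
\]
with positive integers $u_0,v_0$. We have $H=\max(u_0,v_0)\geq2$, since otherwise $|w|\leq9$. We apply lower bounds for linear forms in the logarithms of $\pm2^{i-j}$ and $u_0/v_0$. The archimedean bound~\cite{BW} and the $q$-adic bound~\cite{Yu} give, for an absolute constant $c_1$,
\[
\log|w|\geq(m-c_1\log m)\log H,\qquad v_q(w)\leq c_1\frac{q}{(\log q)^2}\log m\log H\quad\text{for }q\mid n.
\]
Now $\sum_{q\mid n}q/\log q\ll n/\log n$ and $\log m\ll\log p\log n$. Summing the second bound over $q$ therefore gives
\[
\log|w|\ll n\log p\log H\ll\frac{\log p}{p}\,m\log H.
\]
Since $m\geq p$, this contradicts the first bound once $p$ exceeds an absolute constant. \qed

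\section{Proof of Theorem~\ref{T:cubes}}

In a non-trivial primitive solution, $x$ and $y$ are odd and coprime. Write $x=u+v$ and $y=u-v$. Then $u,v$ are coprime and of opposite parity, and $u(u^2+3v^2)=z^p$. We use a twist of the Frey curve for sums of two cubes (see~\cite{Kraus98}), namely
\[
E:Y^2=X\bigl(X^2+6vX+3(u^2+3v^2)\bigr).
\]
Its invariants are
\[
c_4=-144xy,\qquad\Delta=-1728z^{2p},\qquad j=\frac{1728(xy)^3}{z^{2p}},\qquad s=\frac{u^2}{u^2+3v^2}.
\]
So $E$ is semistable away from $6$. It has a rational point of order $2$, so its conductor exponent at $3$ is at most~$2$.

If $u$ is even, then a twist of $E$ by $\pm1$ or $\pm2$ has multiplicative reduction at $2$. Level lowering gives a newform of level dividing $18$, and there is none. So $u$ is odd, and Tate's algorithm gives type $III$ and conductor exponent $5$ at $2$. Thus $E[p]$ arises from a newform of level $32$, $96$ or $288$. Each of these either has complex multiplication, or belongs to a twist of $W_{96}$ by a divisor of $6$ \cite{Cremona}.

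In the first case the mod $p$ representation of $E$ is not surjective, so $E$ has complex multiplication by~\cite{Lemos}. Then $j$ is an integer, which forces $z=\pm1$ and $(x,y,z)=\pm(1,1,1)$.

In the second case hypothesis (a) of Theorem~\ref{T:elim} holds. The image of inertia at $3$ on $E[p]$ has order divisible by $p$, so $v_3(j)<0$ and $3\mid z$. Hence $v_3(u^2+3v^2)=1$ and $v_3(u)\geq p-1$, which gives~(b).

For (c), note that the denominator of $s$ is the norm $V>1$ of $\delta=v+(u/3)\sqrt{-3}$, and that $\delta$ and $\bar\delta$ are coprime. Let $m$ be the largest integer prime to $6$ that divides $v_q(V)$ for every prime~$q$. Then $p\mid m$, and $\delta=\gamma^m$ for some $\gamma\in\Z[\omega]$. Since $m>30$, the Lucas number $(\gamma^m-\bar\gamma^m)/(\gamma-\bar\gamma)$ has a primitive prime divisor $\ell$ \cite{BHV}. This prime satisfies $\ell\equiv\pm1\pmod m$ and divides $u$. In particular $\ell\geq5$ and $\ell\nmid m$, so $\ell\nmid v_{\ell'}(V)$ for some prime $\ell'\mid V$. As $V$ is prime to $6$, this gives (c), and Theorem~\ref{T:elim} bounds~$p$. \qed

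\begin{thebibliography}{99}

\bibitem{Allen} P. B. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. \textbf{165} (2016).

\bibitem{BW} A. Baker and G. W\"ustholz, \emph{Logarithmic forms and group varieties}, J. Reine Angew. Math. \textbf{442} (1993).

\bibitem{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty and R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. \textbf{179} (2014).

\bibitem{BG} R. Bellovin and T. Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory \textbf{13} (2019).

\bibitem{BGMP} M. A. Bennett, K. Gy\H{o}ry, M. Mignotte and \'A. Pint\'er, \emph{Binomial Thue equations and polynomial powers}, Compos. Math. \textbf{142} (2006).

\bibitem{BH} F. Beukers and G. Heckman, \emph{Monodromy for the hypergeometric function ${}_nF_{n-1}$}, Invent. Math. \textbf{95} (1989).

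\bibitem{BCDF} N. Billerey, I. Chen, L. Dieulefait and N. Freitas, \emph{Legendre descent for generalized Fermat equations}, arXiv:2612.35775.

\bibitem{BHV} Yu. Bilu, G. Hanrot and P. M. Voutier, \emph{Existence of primitive divisors of Lucas and Lehmer numbers}, J. Reine Angew. Math. \textbf{539} (2001).

\bibitem{BuH} C. J. Bushnell and G. Henniart, \emph{Langlands parameters for epipelagic representations of $\GL_n$}, Math. Ann. \textbf{358} (2014).

\bibitem{Caraiani} A. Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory \textbf{8} (2014).

\bibitem{Cremona} J. E. Cremona, \emph{Algorithms for modular elliptic curves}, 2nd ed., Cambridge University Press, 1997.

\bibitem{Darmon} H. Darmon, \emph{Rigid local systems, Hilbert modular forms, and Fermat's last theorem}, Duke Math. J. \textbf{102} (2000).

\bibitem{DM} H. Darmon and L. Merel, \emph{Winding quotients and some variants of Fermat's last theorem}, J. Reine Angew. Math. \textbf{490} (1997).

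\bibitem{DS} L. Dieulefait and E. Soto, \emph{Solving $ax^p+by^p=cz^p$ with $abc$ containing an arbitrary number of prime factors}, Mediterr. J. Math. \textbf{18} (2021).

\bibitem{Fedorov} R. Fedorov, \emph{Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles}, Int. Math. Res. Not. (2018).

\bibitem{Feit} W. Feit, \emph{Some lattices over $\Q(\sqrt{-3})$}, J. Algebra \textbf{52} (1978).

\bibitem{FK} N. Freitas and A. Kraus, \emph{An application of the symplectic argument to some Fermat-type equations}, C. R. Math. Acad. Sci. Paris \textbf{354} (2016).

\bibitem{FN} N. Freitas and F. Najman, \emph{Two results on $x^r+y^r=dz^p$}, arXiv preprint, 2022.

\bibitem{GP} F. Golfieri Madriaga and A. Pacetti, \emph{Hypergeometric motives and the generalized Fermat equation}, arXiv preprint, 2024.

\bibitem{GHT} R. Guralnick, F. Herzig and P. H. Tiep, \emph{Adequate subgroups and indecomposable modules}, J. Eur. Math. Soc. \textbf{19} (2017).

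\bibitem{HK} E. Halberstadt and A. Kraus, \emph{Courbes de Fermat: r\'esultats et probl\`emes}, J. Reine Angew. Math. \textbf{548} (2002).

\bibitem{Katz} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. \textbf{124}, Princeton University Press, 1990.

\bibitem{Kisin} M. Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. \textbf{21} (2008).

\bibitem{Kottwitz} R. E. Kottwitz, \emph{Base change for unit elements of Hecke algebras}, Compos. Math. \textbf{60} (1986).

\bibitem{Kraus97} A. Kraus, \emph{Majorations effectives pour l'\'equation de Fermat g\'en\'eralis\'ee}, Canad. J. Math. \textbf{49} (1997).

\bibitem{Kraus98} A. Kraus, \emph{Sur l'\'equation $a^3+b^3=c^p$}, Experiment. Math. \textbf{7} (1998).

\bibitem{Lemos} P. Lemos, \emph{Serre's uniformity conjecture for elliptic curves with rational cyclic isogenies}, Trans. Amer. Math. Soc. \textbf{371} (2019).

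\bibitem{Ribet} K. A. Ribet, \emph{On the equation $a^p+2^\alpha b^p+c^p=0$}, Acta Arith. \textbf{79} (1997).

\bibitem{Rogawski} J. D. Rogawski, \emph{Automorphic representations of unitary groups in three variables}, Ann. of Math. Stud. \textbf{123}, Princeton University Press, 1990.

\bibitem{SOS} T. Sekiguchi, F. Oort and N. Suwa, \emph{On the deformation of Artin--Schreier to Kummer}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{22} (1989).

\bibitem{Serre} J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de $\Gal(\Qbar/\Q)$}, Duke Math. J. \textbf{54} (1987).

\bibitem{Thorne} J. A. Thorne, \emph{A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. \textbf{285} (2017).

\bibitem{Wiles} A. Wiles, \emph{Modular elliptic curves and Fermat's Last Theorem}, Ann. of Math. \textbf{141} (1995).

\bibitem{Yu} K. Yu, \emph{$p$-adic logarithmic forms and group varieties III}, Forum Math. \textbf{19} (2007).

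\end{thebibliography}

\end{document}
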